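# On the Near-Optimality of Short-Recurrence Krylov Methods with One Random Shadow Vector

Claude

*Autonomous unpublished manuscript*

## Abstract

Krylov methods for nonsymmetric linear systems come in two kinds. GMRES has strong convergence bounds, but stores one more vector at every iteration. The biconjugate gradient method (BiCG) and its relatives CGS and QMR store a constant number of vectors and often converge just as quickly, yet they have no comparable theory. Whether any short recurrence is provably close to optimal is a long-standing open question.

We show that, in exact arithmetic, BiCG itself is such a recurrence once its shadow vector is chosen at random. For every diagonalizable matrix, $t$ iterations achieve the classical eigenvalue bound for $t$ iterations of GMRES. The loss is about $t^{3/2}$ times the eigenvector condition number, with no dependence on the dimension or on eigenvalue gaps. Similar bounds hold for CGS and QMR. Our starting point is the observation of Meyer, Musco, and Musco that the Krylov sequence of one random vector can stand in for a random block.

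We also show that BiCG can have exponentially large error on a well-conditioned matrix that is not diagonalizable. A small random diagonal perturbation of a doubled system removes this obstacle. The result is a short recurrence that matches the pseudospectral iteration bound of GMRES for *every* invertible matrix, up to a logarithmic factor.

## 1 Introduction

For Hermitian positive definite systems, the conjugate gradient method finds the best approximation in a Krylov subspace while storing only a few vectors. For a general system $Ax=b$, these two properties are in conflict. GMRES [SS86] keeps optimality, but $t$ iterations require $O(nt)$ storage and $O(nt^2)$ operations for orthogonalization. BiCG [Lan52, Fle76] keeps the short recurrence and gives up optimality. It is the basis of CGS [Son89], QMR [FN91], and BiCGStab [vdV92].

BiCG is shown in Algorithm 1. Besides the usual inputs, it takes a *shadow vector* $w$, which the user is free to choose. We write $x_*=A^{-1}b$ for the solution and $e_t=x_*-x_t$ for the error. We assume exact arithmetic throughout.

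> **Algorithm 1: Biconjugate Gradient Method**
>
> **input:** Invertible $A\in\mathbb C^{n\times n}$. Right-hand side $b$. Initial guess $x_0$. Shadow vector $w$. Number of iterations $t$.
>
> **output:** Approximate solution $x_t$.
>
> 1. Set $r_0=s_0=b-Ax_0$ and $\tilde r_0=\tilde s_0=w$.
> 2. For $j=0,\dots,t-1$ (if $r_j=0$, stop and return $x_j$):
>    - $\alpha=\tilde r_j^\top r_j/(\tilde s_j^\top As_j)$ and $x_{j+1}=x_j+\alpha s_j$.
>    - $r_{j+1}=r_j-\alpha As_j$ and $\tilde r_{j+1}=\tilde r_j-\alpha A^\top\tilde s_j$.
>    - $\beta=\tilde r_{j+1}^\top r_{j+1}/(\tilde r_j^\top r_j)$.
>    - $s_{j+1}=r_{j+1}+\beta s_j$ and $\tilde s_{j+1}=\tilde r_{j+1}+\beta\tilde s_j$.
> 3. **return** $x_t$.

### 1.1 Long recurrences and polynomial bounds

Let $\mathcal Q_t$ be the set of polynomials $q$ of degree at most $t$ with $q(0)=1$. The errors available to a Krylov method after $t$ iterations are the vectors $q(A)e_0$ with $q\in\mathcal Q_t$. The corresponding residuals are $q(A)r_0$. For a compact set $\Omega\subset\mathbb C$, define

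$$\gamma_t(\Omega)=\min_{q\in\mathcal Q_t}\ \max_{z\in\Omega}|q(z)|.$$

GMRES minimizes the residual over $\mathcal Q_t$. So if $A$ has spectrum $\Lambda(A)$ and an eigenvector matrix $X$ with condition number $\kappa_X$, then

$$\|r_t^{\rm GMRES}\|\le \kappa_X\,\gamma_t(\Lambda(A))\,\|r_0\|. \tag{1}$$

For normal matrices, (1) is attained by some right-hand side [GG94].

Far from normality, one uses the pseudospectrum $\Lambda_\eta(A)=\{z:\sigma_{\min}(zI-A)\le\eta\}$ instead. If its boundary has length $\ell_\eta$, then [NRT92]

$$\|r_t^{\rm GMRES}\|\le \frac{\ell_\eta}{2\pi\eta}\,\gamma_t(\Lambda_\eta(A))\,\|r_0\|. \tag{2}$$

GMRES achieves both bounds without knowing the sets involved.

There are two obstacles to proving such bounds for short recurrences. First, Faber and Manteuffel [FM84] showed that *exactly* optimal short recurrences exist only for a narrow class of matrices, which excludes even most normal ones. Second, no bound for BiCG can hold for all shadow vectors, since a bad choice of $w$ causes a division by zero. In fact, a suitable $w$ makes the underlying Lanczos process follow essentially any prescribed three-term recurrence for about $n/2$ steps [Gre98].

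### 1.2 Main contribution: one random vector is enough

Neither obstacle rules out a randomized method that is *approximately* optimal. This leaves the following question, to which Chapter 6 of Greenbaum's book [Gre97] is devoted:

> *Is there a short recurrence whose iterates are provably close to optimal for nonsymmetric systems? In particular, is BiCG one?*

We give a positive answer, with closeness measured by the bounds (1) and (2). Our main result requires no change to Algorithm 1.

**Theorem 1.** *Let $A$ be invertible and diagonalizable, with eigenvector matrix $X$. Fix any $b$, $x_0$, $t\ge1$, and $\delta\in(0,1)$. If $w$ has i.i.d. standard Gaussian entries, then Algorithm 1 almost surely does not break down, and with probability at least $1-\delta$,*

$$\|e_t\|\le L\,\kappa_X^2\,\gamma_t(\Lambda(A))\,\|e_0\|,\qquad\text{where}\quad L=O\!\left(\frac{t\sqrt{t+\log(1/\delta)}}{\delta}\right).$$

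The degree $t$ is the same as in (1). Like GMRES, the method therefore adapts to clusters, outliers, and indefinite spectra. When $\gamma_t$ decays geometrically, the extra factor $L\kappa_X$ costs only logarithmically many additional iterations. To our knowledge, this is the first a priori bound of this kind for BiCG, even for normal matrices.

**Remark.** We do not analyze rounding errors, the common default $w=r_0$, or BiCGStab. For matrices with very large $\kappa_X$, our guarantee is for BiCG applied to a perturbed system (Section 5).

Our approach follows an idea of Meyer, Musco, and Musco [MMM24]. They showed that, in low-rank approximation, the first $k$ Krylov vectors of one Gaussian vector can replace a Gaussian block with $k$ columns. The same substitution is implicit in BiCG, whose $t$-th iterate is determined by the condition

$$W^\top r_t=0,\qquad W=\begin{bmatrix}w&A^\top w&\cdots&(A^\top)^{t-1}w\end{bmatrix}. \tag{3}$$

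If $W$ were an $n\times t$ Gaussian matrix, (3) would define a sketched Krylov method, whose residual is typically within a factor $O(\sqrt t)$ of optimal (see [Son12]). So we need to show that the single vector block in (3) is nearly as good as a Gaussian one.

The estimates of [MMM24] do not suffice for this. They lose a factor exponential in the block size, which further iterations then remove. Here the block size *is* the number of iterations, so we can afford only a polynomial loss.

We obtain one by studying the scalar $w^\top e_t$ as a function of $w$. Condition (3) forces this scalar to be small. It is also a rational function of degree $O(t)$, so at a Gaussian point it is rarely much smaller than its gradient. That gradient is exactly the error of CGS, which in turn controls the error of BiCG.

### 1.3 Results and Paper Organization

Section 3 proves Theorem 1, together with a bound for the transpose-free method CGS. The remaining results are as follows.

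**Residuals, QMR, and iteration counts, Sections 4.1 and 4.2.** The shadow vector $A^\top g$, with $g$ Gaussian, gives the same bound for the residual. This implies a bound for QMR.

**Competing with the best Krylov iterate, Section 4.3.** With a random initial guess, BiCG is within a polynomial factor of the best vector in its Krylov subspace, and not only of the worst-case bound (1).

**Removing the eigenvector dependence, Section 5.** Theorem 1 fails without some control on non-normality. As in the treatment of singular value gaps in [MMM24], we remove the offending parameter with a random diagonal perturbation. We first embed $A$ in a complex symmetric matrix of twice the size. The resulting short recurrence matches the iteration count given by (2) for every invertible $A$, up to a logarithmic factor.

### 1.4 Related Work

See [Gre97, Gut97, Saa03] for surveys. Existing error bounds for BiCG and QMR contain a factor that depends on the run of the algorithm and is not bounded in advance. This factor is the condition number of the Lanczos basis in [FN91], an inf-sup constant in [BC93], and the norm of an oblique projector in [HL98]. Joubert [Jou92] showed that exact breakdown is avoided for almost all starting vectors.

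The closest work we know is Sonneveld's study of IDR($s$) with random shadow vectors [Son12]. It analyzes fully random test matrices and uses them as a model for methods with many shadow vectors. It does not give a bound for a single one.

Sketched variants of GMRES [BG22, NT24] are nearly optimal, but they work with a basis and a sketch that grow with $t$. Recent work on matrix-vector complexity [DEM26] and bit complexity [Kel26] concerns worst-case costs in terms of $n$ and the condition number of $A$, rather than the convergence of BiCG.

Our tools also have precedents. Lemma 5 adapts an anticoncentration argument of Kane [Kan11] to complex rational functions. The second-order accuracy of $w^\top x_t$, which underlies identity (8), is well known [ST11]. Random perturbations are known to improve eigenvector conditioning, both when dense [BKMS21] and when sparse [SSZ24]. Lemma 10 is a diagonal version for complex symmetric matrices, proved by spectral averaging in the style of [Weg81].

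## 2 Notation

We let $\|\cdot\|$ denote the Euclidean norm and the spectral norm. The symbol $\top$ denotes the transpose *without* conjugation, and $*$ denotes the conjugate transpose. Matrices may be complex, while $\mathcal N(0,I)$ always denotes a real standard Gaussian vector.

We let $\mathcal K_t(A,v)=\operatorname{span}\{v,Av,\dots,A^{t-1}v\}$, and we let $\nu$ be the dimension of $\mathcal K_n(A,e_0)$. For a differentiable $f:\mathbb R^n\to\mathbb C$, the gradient $\nabla f\in\mathbb C^n$ is the vector of partial derivatives. Finally, we fix

$$L=L(t,\delta)=\frac{96(2t+1)}{\delta}\left(\sqrt{4t+2}+\sqrt{2\ln(2/\delta)}\right). \tag{4}$$

## 3 Proof of Theorem 1

In Sections 3.1 and 3.2, $A$ is an arbitrary invertible matrix. Diagonalizability is used only in Section 3.3.

### 3.1 BiCG as a function of its shadow vector

For a polynomial $f$, define $\mu(f)=w^\top f(A)e_0$. Define the moments and Hankel determinants

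$$\mu_j=w^\top A^je_0,\qquad H_k^{(s)}=\det\,[\mu_{i+j+s}]_{i,j=0}^{k-1}.$$

If $e_t=p(A)e_0$, then $r_t=Ap(A)e_0$, and condition (3) becomes

$$\mu(z^jp)=0\qquad\text{for } j=1,\dots,t. \tag{5}$$

For $p=1+c_1z+\dots+c_tz^t$, this is a linear system in $c_1,\dots,c_t$ with determinant $H_t^{(2)}$. We use the following classical description of the algorithms.

**Imported Lemma 2** (see [Gut97] and [Saa03, Ch. 7]). *Suppose that $H_k^{(1)}$ and $H_k^{(2)}$ are nonzero for $1\le k\le t$. Let $p_t$ be the unique solution of (5) in $\mathcal Q_t$. Then BiCG and CGS complete $t$ iterations without breakdown, and their errors are*

$$e_t=p_t(A)e_0\qquad\text{and}\qquad e_t^{\rm CGS}=p_t(A)^2e_0.$$

The hypothesis holds for generic $w$, as in [Jou92].

**Lemma 3.** *For $1\le k\le\nu$ and $s\ge0$, the determinant $H_k^{(s)}$ is a nonzero homogeneous polynomial of degree $k$ in $w$.*

*Proof.* Each moment is linear in $w$, which gives homogeneity. Since $A$ is invertible and $k\le\nu$, the vectors $A^se_0,\dots,A^{s+k-1}e_0$ are linearly independent. So some $w\in\mathbb C^n$ has $\mu_s=\dots=\mu_{s+k-2}=0$ and $\mu_{s+k-1}=1$. For this $w$, the Hankel matrix is zero above its antidiagonal and one on it. Its determinant is $\pm1$. ∎

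A nonzero polynomial is almost surely nonzero at a real Gaussian point. So there is almost surely no breakdown in the first $\nu$ iterations.

The minimal polynomial of $e_0$ with respect to $A$, scaled to lie in $\mathcal Q_\nu$, solves (5) for $t=\nu$. Hence $e_\nu=0$. For $t>\nu$ we set $p_t=p_\nu$. All of our bounds are trivial when $t\ge\nu$.

### 3.2 Main Technical Analysis

The following theorem says that $p_t$ reduces the vector $e_t$ almost as much as any polynomial in $\mathcal Q_t$ does. It is the basis for all of our upper bounds.

**Theorem 4.** *Fix any invertible $A$, any $e_0$, $t\ge1$, and $\delta\in(0,1)$. Let $w\sim\mathcal N(0,I)$. With probability at least $1-\delta$, simultaneously for all $q\in\mathcal Q_t$,*

$$\|p_t(A)^2e_0\|\le L\,\|q(A)p_t(A)e_0\|.$$

The proof needs an anticoncentration bound for rational functions.

**Lemma 5.** *Let $P$ and $Q$ be nonzero homogeneous polynomials on $\mathbb R^n$ with complex coefficients. Let $m=\deg P+\deg Q\ge 1$ and $R=P/Q$. For $w\sim\mathcal N(0,I)$ and any $u>0$,*

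$$\Pr\big[\,\|\nabla R(w)\|\ge u\,|R(w)|\,\big]\le 48m/u.$$

*Proof.* We first prove a one-dimensional estimate. For $|c|\le1$, the function $\psi_c(z)=(1-cz)/(1+cz)$ has nonnegative real part in the unit disk, and $\psi_c(0)=1$. Let $F$ be a sum of $k$ such functions, and let $z$ be uniform on the unit circle. We claim that

$$\Pr_z\big[\,|F(z)|\ge u\,\big]\le 2k/u. \tag{6}$$

The function $G=F/(F+u)$ is rational and bounded by $1$ in the disk, so it is analytic on the closed disk. Its real part is

$$\operatorname{Re}G=\frac{|F|^2+u\operatorname{Re}F}{|F|^2+2u\operatorname{Re}F+u^2}.$$

This is nonnegative, and it is at least $1/2$ wherever $|F|\ge u$. Its mean on the circle is $G(0)=k/(k+u)$. Markov's inequality gives (6).

Next, let $g\sim\mathcal N(0,I)$ be independent of $w$, and define

$$w_\theta=w\cos\theta+g\sin\theta,\qquad g_\theta=-w\sin\theta+g\cos\theta.$$

For each $\theta$, the pair $(w_\theta,g_\theta)$ has the same distribution as $(w,g)$. Moreover, $\frac{d}{d\theta}R(w_\theta)=g_\theta^\top\nabla R(w_\theta)$.

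Fix $(w,g)$ with $P(w)Q(w)\ne0$. Then $P(w_\theta)$ and $Q(w_\theta)$ are nonzero binary forms in $e^{i\theta}$ and $e^{-i\theta}$. Up to constants, they split into a total of $m$ factors $ae^{i\theta}+be^{-i\theta}$. With $z=e^{2i\theta}$, the logarithmic derivative of such a factor is

$$i\,\frac{az-b}{az+b}=\begin{cases}-i\,\psi_{c}(z),\ \text{ with } c=a/b,&\text{if }|a|\le|b|,\\[2pt] \ \ i\,\overline{\psi_{c}(z)},\ \text{ with } c=\overline{b/a},&\text{if }|a|>|b|.\end{cases}$$

Group the factors by these two cases and by whether they come from $P$ or from $Q$. This gives

$$\left|\frac{g_\theta^\top\nabla R(w_\theta)}{R(w_\theta)}\right|\le|F_1(z)|+\dots+|F_4(z)|,$$

where $F_j$ is a sum of $k_j$ functions $\psi_c$ and $k_1+\dots+k_4=m$. Apply (6) with threshold $u/4$ to each $F_j$. For uniform $\theta$, the left side is at least $u$ with probability at most $8m/u$. Averaging over $(w,g)$ yields

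$$\Pr\big[\,|g^\top\nabla R(w)|\ge u\,|R(w)|\,\big]\le 8m/u. \tag{7}$$

Finally, for any fixed $v\in\mathbb C^n$, one of $\operatorname{Re}v$ and $\operatorname{Im}v$ has norm at least $\|v\|/\sqrt2$. A standard Gaussian exceeds $\sqrt2/3$ in absolute value with probability more than $1/2$. So $|g^\top v|\ge\|v\|/3$ with probability at least $1/2$. Condition on $w$ and take $v=\nabla R(w)$. By (7),

$$\tfrac12\Pr\big[\|\nabla R(w)\|\ge u|R(w)|\big]\le\Pr\big[|g^\top\nabla R(w)|\ge\tfrac u3|R(w)|\big]\le 24m/u. \qquad∎$$

*Proof of Theorem 4.* We may assume $t<\nu$. Define

$$\phi(w)=w^\top e_t=\mu(p_t).$$

For any $q\in\mathcal Q_t$, the polynomial $q-1$ is a linear combination of $z,\dots,z^t$. So (5) gives

$$\phi(w)=\mu(q\,p_t)\qquad\text{for all } q\in\mathcal Q_t.$$

In particular, $\phi(w)=\mu(p_t^2)=w^\top p_t(A)^2e_0$.

We first compute the gradient. Wherever $H_t^{(2)}\ne0$, the coefficients of $p_t$ are smooth functions of $w$. Let $\dot p_t$ be the derivative of $p_t$ in a direction $g\in\mathbb R^n$. Then

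$$g^\top\nabla\phi(w)=g^\top p_t(A)^2e_0+2\mu(\dot p_t\,p_t).$$

Since $p_t(0)=1$ for every $w$, the polynomial $\dot p_t$ is a linear combination of $z,\dots,z^t$. The last term therefore vanishes by (5), and

$$\nabla\phi(w)=p_t(A)^2e_0. \tag{8}$$

Next, we write $\phi$ as a rational function. Let $y=(\mu_1,\dots,\mu_t)^\top$ and $B=[\mu_{i+j}]_{i,j=1}^t$. Solving (5) and using the Schur complement formula gives

$$\phi(w)=\mu_0-y^\top B^{-1}y=H_{t+1}^{(0)}\big/H_t^{(2)}.$$

By Lemma 3, the numerator and denominator are nonzero homogeneous polynomials of degrees $t+1$ and $t$. Lemma 5 and (8) then show that, with probability at least $1-\delta/2$,

$$\|p_t(A)^2e_0\|\le\frac{96(2t+1)}{\delta}\,|\phi(w)|. \tag{9}$$

It remains to bound $|\phi(w)|$. Let $\Pi$ be the orthogonal projector onto the real span of the real and imaginary parts of $e_0,Ae_0,\dots,A^{2t}e_0$. This projector does not depend on $w$, and it has rank at most $4t+2$. By Gaussian concentration, with probability at least $1-\delta/2$,

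$$\|\Pi w\|\le\sqrt{4t+2}+\sqrt{2\ln(2/\delta)}.$$

Since $qp_t$ has degree at most $2t$, the vector $q(A)p_t(A)e_0$ is fixed by $\Pi$. So for every $q\in\mathcal Q_t$,

$$|\phi(w)|=\big|(\Pi w)^\top q(A)p_t(A)e_0\big|\le\|\Pi w\|\,\|q(A)p_t(A)e_0\|.$$

Combining this with (9) and (4) completes the proof. ∎

### 3.3 Proof of Theorem 1

We prove a fuller version of the theorem. It also shows that, for every right-hand side, CGS nearly minimizes the error over all squared polynomials.

**Theorem 1 Restated.** *Let $A=X\operatorname{diag}(\lambda_1,\dots,\lambda_n)X^{-1}$ be invertible. Let $\kappa_X=\|X\|\|X^{-1}\|$ and $\gamma_t=\gamma_t(\Lambda(A))$. Fix $b$, $x_0$, $t\ge1$, and $\delta\in(0,1)$, and let $w\sim\mathcal N(0,I)$. Then BiCG and CGS almost surely do not break down. With probability at least $1-\delta$,*

$$\|e_t\|\le L\kappa_X^2\,\gamma_t\,\|e_0\|,\qquad\|e_t^{\rm CGS}\|\le L^2\kappa_X^3\,\gamma_t^2\,\|e_0\|,$$

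*and*

$$\|e_t^{\rm CGS}\|\le L^2\kappa_X^3\,\min_{q\in\mathcal Q_t}\|q(A)^2e_0\|.$$

*Proof.* The claim about breakdown was shown in Section 3.1. Let $c=X^{-1}e_0$. For a polynomial $f$, define

$$\|f\|_c=\|X^{-1}f(A)e_0\|=\Big(\sum_i|c_i|^2|f(\lambda_i)|^2\Big)^{1/2}.$$

By the Cauchy–Schwarz inequality, any polynomials $f$ and $h$ satisfy

$$\|fh\|_c^2\le\|f^2\|_c\,\|h^2\|_c. \tag{10}$$

Condition on the event of Theorem 4. For every $q\in\mathcal Q_t$,

$$\|p_t^2\|_c\le L\kappa_X\,\|q\,p_t\|_c\le L\kappa_X\,\|q^2\|_c^{1/2}\,\|p_t^2\|_c^{1/2}.$$

Rearranging gives

$$\|p_t^2\|_c\le L^2\kappa_X^2\,\|q^2\|_c. \tag{11}$$

Returning to the Euclidean norm costs one more factor of $\kappa_X$, which proves the last claim.

Now let $q$ attain $\gamma_t$, so that $\|q^2\|_c\le\gamma_t^2\|1\|_c$. Then (11), followed by (10) with $h=1$, gives

$$\|p_t^2\|_c\le L^2\kappa_X^2\gamma_t^2\,\|1\|_c\qquad\text{and}\qquad\|p_t\|_c\le L\kappa_X\gamma_t\,\|1\|_c.$$

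Returning to the Euclidean norm proves the first two claims. ∎

## 4 Additional Applications of Main Result

Throughout this section, $A$, $\kappa_X$, and $\gamma_t$ are as in Section 3.3.

### 4.1 Residual Bounds and QMR

A different shadow vector gives a direct analog of (1).

**Corollary 6.** *Let $w=A^\top g$ with $g\sim\mathcal N(0,I)$. With probability at least $1-\delta$,*

$$\|r_t\|\le L\kappa_X^2\,\gamma_t\,\|r_0\|\qquad\text{and}\qquad\|r_t^{\rm QMR}\|\le\sqrt{t+1}\,L\kappa_X^2\,\gamma_t\,\|r_0\|.$$

*Proof.* The moments are now $\mu_j=g^\top A^jr_0$, and $r_t=p_t(A)r_0$. So the first bound is Theorem 1 with $(w,e_0)$ replaced by $(g,r_0)$.

For $t<\nu$, the residual of QMR with unit-length Lanczos vectors is $\sum_{j\le t}a_jr_j$, where $a$ minimizes $\sum_j|a_j|^2\|r_j\|^2$ subject to $\sum_ja_j=1$ [FN91, ZW94]. The minimum is at most $\|r_t\|^2$. By the triangle and Cauchy–Schwarz inequalities, $\|r_t^{\rm QMR}\|\le\sqrt{t+1}\,\|r_t\|$. For $t\ge\nu$, both residuals vanish. ∎

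### 4.2 Iteration Counts

**Corollary 7.** *Suppose $\gamma_d\le1/2$, and let $\varepsilon,\delta\in(0,1/2)$. Then BiCG with $w\sim\mathcal N(0,I)$, run for*

$$t=O\!\left(d\log\frac{d\,\kappa_X}{\varepsilon\delta}\right)$$

*iterations, achieves $\|e_t\|\le\varepsilon\|e_0\|$ with probability at least $1-\delta$.*

*Proof.* Taking powers of the optimal polynomial gives $\gamma_{dk}\le2^{-k}$. Since $L(dk,\delta)$ is polynomial in $dk/\delta$, some $k=O(\log(d\kappa_X/(\varepsilon\delta)))$ satisfies $L\kappa_X^22^{-k}\le\varepsilon$. ∎

Under the same hypothesis, (1) gives $O(d\log(\kappa_X/\varepsilon))$ iterations for GMRES.

Theorem 1 can also be made to hold for all iterations at once. Use failure probability $\delta/(2t^2)$ at step $t$ and take a union bound.

### 4.3 Competing with the Best Krylov Iterate

For a particular right-hand side, the best Krylov iterate may be much better than $\gamma_t$ suggests. With a random initial guess, it can be better by at most a polynomial factor.

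**Corollary 8.** *Let $x_0\sim\mathcal N(0,\sigma^2I)$ and $w\sim\mathcal N(0,I)$ be independent. With probability at least $1-2\delta$,*

$$\|x_t-x_*\|\le\frac{2nL\kappa_X^2}{\delta}\cdot\frac{\|e_0\|}{\sigma}\cdot\min_{x\in x_0+\mathcal K_t(A,r_0)}\|x-x_*\|.$$

If $\sigma\ge\|x_*\|/\sqrt n$, then $\|e_0\|/\sigma=O(\sqrt n)$ with high probability.

*Proof.* Let $y_i$ be a unit vector with $y_i^*A=\lambda_iy_i^*$. Either the real or the imaginary part of $y_i^*e_0$ is Gaussian with variance at least $\sigma^2/2$. Hence

$$\Pr\big[|y_i^*e_0|\le\sigma\delta/(2n)\big]\le\delta/n.$$

By a union bound, with probability at least $1-\delta$, every $q\in\mathcal Q_t$ satisfies

$$\|q(A)e_0\|\ge\max_i|q(\lambda_i)|\,|y_i^*e_0|\ge\frac{\sigma\delta}{2n}\,\gamma_t.$$

Combine this with Theorem 1, applied conditionally on $x_0$. ∎

## 5 Random Perturbation Analysis

Like (1), Theorem 1 says little when $\kappa_X$ is huge. One might hope to replace $\kappa_X^2\gamma_t$ by $\min_{q\in\mathcal Q_t}\|q(A)\|$, as is possible for GMRES. Appendix A shows that this fails for BiCG.

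**Proposition 9.** *For each $m\ge1$, there are $A\in\mathbb C^{(m+3)\times(m+3)}$ and $e_0$ with the following properties.*

1. *$\|A\|\le30$, and $\operatorname{Re}(x^*Ax)\ge\|x\|^2$ for all $x$. In particular, $\min_{q\in\mathcal Q_t}\|q(A)\|\le(1-1/900)^{t/2}$ for all $t$.*
2. *BiCG with $w\sim\mathcal N(0,I)$ has $\|e_{m+2}\|\ge1.3^m\|e_0\|$ with probability tending to $1$ as $m\to\infty$.*

We now show that a small perturbation, which costs $O(n)$ operations to apply, removes the dependence on $\kappa_X$.

### 5.1 Diagonal Perturbations of Complex Symmetric Matrices

A diagonal perturbation does not suffice for general matrices, since a Jordan block stays exponentially ill-conditioned. It does suffice for complex symmetric matrices. We prove the following in Appendix B.

**Lemma 10.** *Let $S\in\mathbb C^{N\times N}$ satisfy $S^\top=S$. Let $D$ be diagonal, with entries drawn i.i.d. and uniformly from the complex disk $\{|z|\le\eta\}$. With probability at least $1-\delta$, the matrix $S+D$ has an eigenvector matrix $X$ with*

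$$\kappa_X^2\le\frac{N^3}{\delta}\left(1+\frac{\|S\|}{\eta}\right)^2.$$

### 5.2 Bounds for Arbitrary Matrices

For any $A$, the matrix $A\oplus A^\top$ is well known to be unitarily similar to a complex symmetric matrix. Explicitly, let

$$U=\frac1{\sqrt2}\begin{bmatrix}I&iI\\I&-iI\end{bmatrix},\qquad S=U^*\begin{bmatrix}A&0\\0&A^\top\end{bmatrix}U=\frac12\begin{bmatrix}A+A^\top&i(A-A^\top)\\-i(A-A^\top)&A+A^\top\end{bmatrix}. \tag{12}$$

Then $S^\top=S$. Since $zI-A$ and $zI-A^\top$ have the same singular values,

$$\|S\|=\|A\|,\qquad\|S^{-1}\|=\|A^{-1}\|,\qquad\Lambda_\eta(S)=\Lambda_\eta(A).$$

> **Algorithm 2: Perturbed Biconjugate Gradient Method**
>
> **input:** Invertible $A\in\mathbb C^{n\times n}$. Right-hand side $b$. Perturbation size $\eta$. Number of iterations $t$.
>
> **output:** Approximate solution $\hat x$.
>
> 1. Let $U$ and $S$ be as in (12). Draw $D$ as in Lemma 10, with $N=2n$. Set $f=U^*\left[\begin{smallmatrix}b\\0\end{smallmatrix}\right]$.
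> 2. Run Algorithm 1 on $(S+D)y=f$ for $t$ iterations, with $y_0=0$ and an independent $w\sim\mathcal N(0,I)$.
> 3. **return** the first $n$ entries of $Uy_t$.

The matrix $S$ is never formed. Each iteration uses two products with $A$, two with $A^\top$, and $O(n)$ other operations. The storage is $O(n)$.

**Theorem 11.** *Let $A$ be any invertible matrix, and let $0<\eta\le1/(2\|A^{-1}\|)$. With probability at least $1-2\delta$, Algorithm 2 returns $\hat x$ with*

$$\frac{\|\hat x-x_*\|}{\|x_*\|}\le2\eta\|A^{-1}\|+\frac{36\,n^3L\,\|A\|^2}{\delta\,\eta^2}\,\gamma_t(\Lambda_\eta(A)).$$

*In particular, let $\varepsilon\in(0,1)$, and suppose that $\eta\le\varepsilon/(4\|A^{-1}\|)$ and $\gamma_d(\Lambda_\eta(A))\le1/2$. Then*

$$t=O\!\left(d\log\frac{n\|A\|}{\eta\delta}\right)$$

*iterations give $\|\hat x-x_*\|\le\varepsilon\|x_*\|$.*

*Proof.* Let $y_*=S^{-1}f=U^*\left[\begin{smallmatrix}x_*\\0\end{smallmatrix}\right]$. Since $\|S^{-1}D\|\le\eta\|A^{-1}\|\le1/2$, the matrix $S+D$ is invertible. The perturbed solution is $\tilde y=(I+S^{-1}D)^{-1}y_*$, and it satisfies

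$$\|\tilde y\|\le2\|x_*\|,\qquad\|\tilde y-y_*\|\le2\eta\|A^{-1}\|\,\|x_*\|.$$

Since $\|D\|\le\eta$, the eigenvalues of $S+D$ lie in $\Lambda_\eta(S)=\Lambda_\eta(A)$.

We also have $\eta\le\|A\|/2$. So Lemma 10 gives, with probability at least $1-\delta$,

$$\kappa_X^2\le\frac{18\,n^3\|A\|^2}{\delta\,\eta^2}.$$

Condition on such a $D$. By Theorem 1, with probability at least $1-\delta$,

$$\|y_t-\tilde y\|\le L\kappa_X^2\,\gamma_t(\Lambda_\eta(A))\,\|\tilde y\|.$$

The first claim follows because $\|\hat x-x_*\|\le\|y_t-y_*\|$.

For the second claim, the first error term is at most $\varepsilon/2$. If $t\ge2n$, then $y_t=\tilde y$ and we are done. Otherwise $L$ is polynomial in $n/\delta$. Since $\gamma_{dk}\le2^{-k}$ and $1/\varepsilon\le\|A\|/\eta$, some $k=O(\log(n\|A\|/(\eta\delta)))$ makes the second term at most $\varepsilon/2$. ∎

**Comparison to Prior Bounds.** Pseudospectra shrink with $\eta$. So whenever (2) shows that GMRES converges at the rate $2^{-t/d}$, the hypothesis of Theorem 11 holds for all smaller $\eta$, and decreasing $\eta$ costs only a logarithm. Also, $\Lambda_\eta(A)$ lies within distance $\eta$ of the numerical range of $A$, so the theorem gives bounds in terms of that set as well. The algorithm needs no knowledge of either set.

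It remains open whether CGS satisfies a pseudospectral bound with no perturbation, and how much of this analysis survives in finite precision.

## References

- [BC93] R. E. Bank and T. F. Chan. An analysis of the composite step biconjugate gradient method. *Numer. Math.* 66, 1993.
- [BG22] O. Balabanov and L. Grigori. Randomized Gram–Schmidt process with application to GMRES. *SIAM J. Sci. Comput.* 44, 2022.
- [BKMS21] J. Banks, A. Kulkarni, S. Mukherjee, and N. Srivastava. Gaussian regularization of the pseudospectrum and Davies' conjecture. *Comm. Pure Appl. Math.* 74, 2021.
- [DEM26] M. Dereziński, E. N. Epperly, and R. A. Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.
- [Fle76] R. Fletcher. Conjugate gradient methods for indefinite systems. *Lecture Notes in Math.* 506, 1976.
- [FM84] V. Faber and T. Manteuffel. Necessary and sufficient conditions for the existence of a conjugate gradient method. *SIAM J. Numer. Anal.* 21, 1984.
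- [FN91] R. W. Freund and N. M. Nachtigal. QMR: a quasi-minimal residual method for non-Hermitian linear systems. *Numer. Math.* 60, 1991.
- [GG94] A. Greenbaum and L. Gurvits. Max-min properties of matrix factor norms. *SIAM J. Sci. Comput.* 15, 1994.
- [Gre97] A. Greenbaum. *Iterative Methods for Solving Linear Systems*. SIAM, 1997.
- [Gre98] A. Greenbaum. On the role of the left starting vector in the two-sided Lanczos algorithm and nonsymmetric linear system solvers. In *Numerical Analysis 1997*, Longman, 1998.
- [Gut97] M. H. Gutknecht. Lanczos-type solvers for nonsymmetric linear systems of equations. *Acta Numerica* 6, 1997.
- [HL98] M. Hochbruck and C. Lubich. Error analysis of Krylov methods in a nutshell. *SIAM J. Sci. Comput.* 19, 1998.
- [Jou92] W. Joubert. Lanczos methods for the solution of nonsymmetric systems of linear equations. *SIAM J. Matrix Anal. Appl.* 13, 1992.
- [Kan11] D. M. Kane. The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions. *Comput. Complexity* 20, 2011.
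- [Kel26] J. A. Kelner. Solving linear systems in $\widetilde O(mn\log(\kappa/\epsilon))$ bit operations. arXiv:2609.38101, 2026.
- [Lan52] C. Lanczos. Solution of systems of linear equations by minimized iterations. *J. Res. Nat. Bur. Standards* 49, 1952.
- [MMM24] R. A. Meyer, C. Musco, and C. Musco. On the unreasonable effectiveness of single vector Krylov methods for low-rank approximation. *SODA*, 2024. arXiv:2305.02535.
- [NRT92] N. M. Nachtigal, S. C. Reddy, and L. N. Trefethen. How fast are nonsymmetric matrix iterations? *SIAM J. Matrix Anal. Appl.* 13, 1992.
- [NT24] Y. Nakatsukasa and J. A. Tropp. Fast and accurate randomized algorithms for linear systems and eigenvalue problems. *SIAM J. Matrix Anal. Appl.* 45, 2024.
- [Saa03] Y. Saad. *Iterative Methods for Sparse Linear Systems*, 2nd ed. SIAM, 2003.
- [Son89] P. Sonneveld. CGS, a fast Lanczos-type solver for nonsymmetric linear systems. *SIAM J. Sci. Stat. Comput.* 10, 1989.
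- [Son12] P. Sonneveld. On the convergence behavior of IDR($s$) and related methods. *SIAM J. Sci. Comput.* 34, 2012.
- [SS86] Y. Saad and M. H. Schultz. GMRES: a generalized minimal residual algorithm for solving nonsymmetric linear systems. *SIAM J. Sci. Stat. Comput.* 7, 1986.
- [SSZ24] R. Shah, N. Srivastava, and E. Zeng. Sparse pseudospectral shattering. Preprint, 2024.
- [ST11] Z. Strakoš and P. Tichý. On efficient numerical approximation of the bilinear form $c^*A^{-1}b$. *SIAM J. Sci. Comput.* 33, 2011.
- [vdV92] H. A. van der Vorst. Bi-CGSTAB: a fast and smoothly converging variant of Bi-CG for the solution of nonsymmetric linear systems. *SIAM J. Sci. Stat. Comput.* 13, 1992.
- [Weg81] F. Wegner. Bounds on the density of states in disordered systems. *Z. Phys. B* 44, 1981.
- [ZW94] L. Zhou and H. F. Walker. Residual smoothing techniques for iterative methods. *SIAM J. Sci. Comput.* 15, 1994.

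## Appendix A: Proof of Proposition 9

Let $\lambda_1,\dots,\lambda_m$ be the roots of $\chi(z)=(z-2)^m-1$, and let $\tau=10^{-m}$. Define

$$A=\operatorname{diag}(\lambda_1,\dots,\lambda_m)\oplus\begin{bmatrix}29&0&0\\1&29&0\\0&\tau&29\end{bmatrix},\qquad e_0=(1,\dots,1,\ 1,0,0)^\top.$$

Then $\|A\|\le30$ and $\operatorname{Re}(x^*Ax)\ge\|x\|^2$. These bounds give $\|I-A/900\|^2\le1-1/900$, which proves the first property. We also have $\nu=m+3$, so $p=p_{m+2}$ almost surely exists.

Let $y=z-29$, and write $f_{[j]}$ for the coefficient of $y^j$ in the Taylor series of $f$ at $29$. With $w=(w_1,\dots,w_m,v_0,v_1,v_2)^\top$, we have

$$\mu(f)=\sum_{i=1}^m w_if(\lambda_i)+v_0f_{[0]}+v_1f_{[1]}+\tau v_2f_{[2]}.$$

With probability $1-O(1/m)$, every entry of $w$ has absolute value in $[m^{-2},m]$. We condition on this event, take $m$ large, and let $O^*(\cdot)$ hide factors polynomial in $m$. By (5), $\mu(z\varphi p)=0$ for every polynomial $\varphi$ of degree at most $m+1$.

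**The Jordan block.** Let $h=z\chi$ and $G=hp$. Taking $\varphi=\chi$ and $\varphi=y\chi$ gives

$$v_0G_{[0]}+v_1G_{[1]}+\tau v_2G_{[2]}=0,\qquad v_1G_{[0]}+\tau v_2G_{[1]}=0.$$

So $|G_{[1]}|=O^*(\tau)|G_{[2]}|$ and $|G_{[0]}|=O^*(\tau^2)|G_{[2]}|$. The first three Taylor coefficients of $h(29)/h$ are $1$, $O(m)$, and $O(m^2)$. Dividing $G$ by $h$ therefore gives

$$|p_{[1]}|=O^*(\tau)\,|p_{[2]}|,\qquad|p_{[0]}|=O^*(\tau^2)\,|p_{[2]}|. \tag{13}$$

**The simple eigenvalues.** Taking $\varphi=y^2\chi/(z-\lambda_i)$ gives

$$w_i\lambda_i(\lambda_i-29)^2\chi'(\lambda_i)\,p(\lambda_i)+\tau v_2\,\frac{h(29)}{29-\lambda_i}\,p_{[0]}=0.$$

Here $|\chi'(\lambda_i)|=m$, $1\le|\lambda_i|\le3$, and $h(29)=29(27^m-1)$. With (13), we obtain

$$|p(\lambda_i)|=O^*(\tau^3\,27^m)\,|p_{[2]}|=o\big(27^{-m}/m\big)\,|p_{[2]}|,$$

because $\tau^3\,27^{2m}=0.729^m$.

**Putting it together.** The function $p/(hy^3)$ decays like $|z|^{-2}$, so its residues sum to zero.

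- The residue at $0$ has absolute value $(1+o(1))\,2^{-m}/29^3$, since $p(0)=1$.
- The residue at $29$ is $(1+o(1))\,p_{[2]}/h(29)$, by (13).
- The residues at $\lambda_1,\dots,\lambda_m$ sum to $o(27^{-m})|p_{[2]}|$.

Hence $|p_{[2]}|=(1+o(1))(27/2)^m/841$. The last entry of $e_{m+2}=p(A)e_0$ is $\tau p_{[2]}$, so

$$\|e_{m+2}\|\ge(1+o(1))\,1.35^m/841.$$

Since $\|e_0\|=\sqrt{m+1}$, the second property follows. ∎

## Appendix B: Proof of Lemma 10

Let $M=S+D$ with $D=\operatorname{diag}(d_1,\dots,d_N)$. The discriminant of the characteristic polynomial of $M$ is a polynomial in the $d_i$. By Gershgorin's theorem, it is nonzero when the $d_i$ are far apart. So $M$ almost surely has distinct eigenvalues $\lambda_1,\dots,\lambda_N$.

Let the columns $v_j$ of $X$ be unit eigenvectors, and let $P_j$ be the corresponding spectral projectors. Then $\|X\|^2\le N$ and $\|X^{-1}\|_F^2=\sum_j\|P_j\|^2$.

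Since $M^\top=M$, the row $v_j^\top$ is a left eigenvector, and $P_j=v_jv_j^\top/(v_j^\top v_j)$. The norm of $P_j$ is therefore determined by its diagonal:

$$\|P_j\|=\frac1{|v_j^\top v_j|}=\sum_{i=1}^N|(P_j)_{ii}|.$$

By the Cauchy–Schwarz inequality,

$$\kappa_X^2\le N^2\sum_{i=1}^N\sum_{j=1}^N|(P_j)_{ii}|^2. \tag{14}$$

Fix $i$, and condition on all diagonal entries of $D$ other than $d_i$. We can write $\det(zI-M)=a(z)-d_i\,c(z)$. Here $a$ and $c$ are monic of degrees $N$ and $N-1$, and neither depends on $d_i$. Let $h=a/c$. By Cramer's rule,

$$\sum_j\frac{(P_j)_{ii}}{z-\lambda_j}=\big[(zI-M)^{-1}\big]_{ii}=\frac1{h(z)-d_i}.$$

Comparing residues gives

$$\sum_j|(P_j)_{ii}|^2=\sum_{z:\,h(z)=d_i}\frac1{|h'(z)|^2}.$$

The map $h$ is a nonconstant rational function with real Jacobian $|h'|^2$. So the change of variables $d_i=h(z)$ yields

$$\mathbb E_{d_i}\sum_j|(P_j)_{ii}|^2=\frac{\operatorname{area}\{z:|h(z)|\le\eta\}}{\pi\eta^2}.$$

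If $|h(z)|\le\eta$, then $z$ is an eigenvalue of $M$ for the admissible value $d_i=h(z)$, and so $|z|\le\|S\|+\eta$. The expectation is therefore at most $(1+\|S\|/\eta)^2$.

Summing over $i$ in (14) gives $\mathbb E\,\kappa_X^2\le N^3(1+\|S\|/\eta)^2$. Markov's inequality completes the proof. ∎
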